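\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{{\mathbf{C}}}
\newcommand{\R}{{\mathbf{R}}}
\newcommand{\Z}{{\mathbf{Z}}}
\newcommand{\bP}{{\mathbf{P}}}
\newcommand{\bL}{{\mathbf{L}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cY}{{\mathcal{Y}}}
\newcommand{\fa}{{\mathfrak{a}}}
\newcommand{\CH}{{\mathrm{CH}}}
\newcommand{\cl}{{\mathrm{cl}}}
\newcommand{\Map}{{\mathrm{Map}}}
\newcommand{\Spec}{{\mathrm{Spec}\,}}
\newcommand{\Sp}{{\mathrm{Sp}\,}}
\newcommand{\MUb}{{\overline{MU}}{}}
\newcommand{\cyc}[1]{\langle #1\rangle}
\newcommand{\nb}{{\bf N.B.}\ }
\newtheorem{thm}[equation]{\bf Theorem}
\newtheorem{lem}[equation]{\bf Lemma}
\newtheorem{prop}[equation]{\bf Proposition}
\newtheorem{cor}[equation]{\bf Corollary}
\newtheorem{quest}[equation]{\bf Question}
\numberwithin{equation}{section}
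\newenvironment{pf}{{\it Proof.}\hskip10pt}{\hfill{\it q.e.d.}\par\vskip10pt}
\title{The Chow Ring of a Stein Compactum\\
and an Oka Principle for Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In their work on Oka's extra-zero problem, Abe, Hamano and Noguchi asked
for the intersection theory of analytic cycles on Stein manifolds.
We prove that the Chow ring of a Stein compactum $K$ is
$MU^{2*}(K)\otimes_{MU^*}\Z$, where $MU$ is complex cobordism.
In codimension one this is Oka's solution of the Cousin II problem.
The same formula gives the Chow ring of every commutative Banach algebra.
We also show that the closed complex submanifolds of codimension $p$ of
any Stein manifold $X$ are classified, up to holomorphic cobordism, by the
homotopy classes of maps $X\to MU(p)$, and we prove a Runge theorem for them.
The proofs use Oka manifolds which parametrize systems of equations
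together with a division of their solutions into zeros and extra-zeros.
\end{abstract}

\section{Introduction.}
By Oka's solution of the Cousin II problem \cite{oka}, in the form given to
it by Serre, the divisors on a Stein manifold $X$ modulo linear equivalence
form the group $H^2(X,\Z)$. Abe, Hamano and Noguchi \cite{ahn} used this to
decide when a divisor can be made principal by adding disjoint
{\it extra-zeros}. They concluded that intersections on $X$ must be governed
by some topological structure, and in \S5 of their paper they raised the
following problem.
\smallskip

{\bf Problem.} {\it Determine the intersection theory of analytic cycles on
Stein manifolds.}
\smallskip

A cycle on a complex manifold $U$ is {\it rationally trivial} if it is of the
form $\pi_*\mathrm{div}(u)$. Here $\pi:W\to U$ is a proper holomorphic map
from a manifold, and $u$ is a meromorphic function vanishing identically on no
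component of $W$. Let $\CH^p(U)$ be the group of locally finite analytic cycles
of codimension $p$ modulo the rationally trivial ones.
A {\it Stein compactum} is a compact subset $K$ of a complex manifold having a
basis of Stein neighborhoods $U$, and we put
$\CH^p(K)=\varinjlim\CH^p(U)$.

Let $MU^*$ denote complex cobordism, taken in the \v Cech sense for compact
spaces, and set
$$
\MUb^*(T)=MU^*(T)\otimes_{MU^*(\mathrm{pt})}\Z .
$$
This ring maps to $H^*(T,\Z)$, in general neither injectively nor surjectively.
A proper holomorphic map $\pi:Y\to X$ of manifolds with $\dim X-\dim Y=p$ has a
class $[Y]\in MU^{2p}(X)$ and a cycle $\cyc{Y}=\pi_*Y$. If $\pi$ is finite, we
call $Y$ a {\it finite manifold of codimension $p$ over $X$}.
Following Totaro \cite{to}, we send an irreducible analytic set $Z$ to the class
$\cl(Z)\in\MUb^{2p}$ of a resolution of its singularities.
Our main result is this.

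\begin{thm}\label{main}
For every Stein compactum $K$ the map $\cl$ is an isomorphism of graded rings
$$
\CH^*(K)\cong \MUb^{2*}(K).
$$
\end{thm}

Thus both the existence of cycles and their rational equivalence are purely
homotopical questions, in every codimension and with integer coefficients.
On the whole of a Stein manifold we obtain the following.

\begin{cor}\label{global}
Let $X$ be a Stein manifold.
\begin{enumerate}
\item[{\rm (i)}] A class in $H^{2p}(X,\Z)$ is the class of an analytic cycle if
and only if it comes from $MU^{2p}(X)$.
\item[{\rm (ii)}] Suppose that $X$ has the homotopy type of a finite complex.
Then $\MUb^{2p}(X)$ is the group of analytic cycles of codimension $p$ on $X$,
modulo those which are rationally trivial on every relatively compact open set.
\end{enumerate}
\end{cor}

For a commutative $\C$-algebra $R$ put
$\CH^*_{\rm lis}(R)=\varinjlim\CH^*(V)$, the colimit over all morphisms from
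$\Spec R$ to smooth affine varieties $V$ (cf.\ \cite{ao}, \S2).

\begin{cor}\label{banach}
If $\cA$ is a commutative unital complex Banach algebra with Gelfand spectrum
$\Sp\cA$, then $\CH^*_{\rm lis}(\cA)\cong\MUb^{2*}(\Sp\cA)$.
\end{cor}

The method also classifies smooth cycles. A closed smooth submanifold of $X$
whose normal bundle has a complex structure of rank $p$ defines a
Pontryagin--Thom map from $X$ to the Thom space $MU(p)$. We call closed complex
submanifolds $Y_0,Y_1\subset X$ {\it holomorphically cobordant} if some closed
complex submanifold of $X\times\C$ meets $X\times\{j\}$ transversally in $Y_j$
for $j=0,1$.

\begin{thm}\label{sub}
Let $X$ be a Stein manifold and $p\geq1$.
\begin{enumerate}
\item[{\rm (i)}] The Pontryagin--Thom construction is a bijection from the set
of holomorphic cobordism classes of closed complex submanifolds of codimension
$p$ onto $[X,MU(p)]$.
\item[{\rm (ii)}] Let $K\subset X$ be compact and $\cO(X)$-convex, and let $Y$
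be a closed complex submanifold of codimension $p$ of a neighborhood of $K$.
Suppose that the germ along $K$ of its Pontryagin--Thom map extends to $X$ up to
homotopy. Then near $K$ the manifold $Y$ is a $C^\infty$ limit of closed complex
submanifolds of $X$.
\end{enumerate}
\end{thm}

\nb In Corollary \ref{global} (ii) the rational equivalence may depend on the
relatively compact set. We do not prove that a single one serves on all of $X$
(see \S6).
\smallskip

The idea is to admit extra-zeros. We write a cycle as an open and closed part
of the solution set of $f(x,t)\in A$, where $f$ is polynomial in auxiliary
variables $t$. A deformation of $f$ which fixes one of the two parts to second
order preserves the division for all values of the parameter, because every new
solution can be given to the other part. Such deformations make the space of
these data an Oka manifold (\S3).

\section{Earlier work.}
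We first recall what was known and where our ideas come from.
\begin{enumerate}
\item[(i)] With rational coefficients, even cohomology classes of Stein manifolds
are represented by analytic cycles by means of Grauert's Oka principle and Chern
classes (Atiyah--Hirzebruch \cite{ah}, Cornalba--Griffiths \cite{cg}).
This fails with integer coefficients \cite{ah}, \cite{bu}. For classes of top
degree see \cite{fss}.
\item[(ii)] Totaro \cite{to} constructed the ring homomorphism $\cl$ for smooth
algebraic varieties, where it is in general far from bijective.
\item[(iii)] Benoist \cite{be1}, \cite{be2} compared the \'etale cohomology of
Stein algebras with singular cohomology. Aoki \cite{ao} proved that the
{\it \'etale} Chow groups of a Banach algebra are the even integral cohomology
groups of its spectrum, and noted that this fails for the ordinary Chow groups.
Corollary \ref{banach} computes the latter.
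\item[(iv)] Finite maps as a model for cobordism appear in Kazarian's work on
multisingularities \cite{ka}. In motivic homotopy theory they appear in
\cite{ehksy}, which builds on Voevodsky's framed correspondences. Our equation
\eqref{quad} is that of the quadrics of Asok--Doran--Fasel \cite{adf}.
\end{enumerate}

We next state the four main results which we use. A complex manifold $Z$ is
{\it Oka} if every holomorphic map to $Z$ from a neighborhood of a compact convex
set $L\subset\C^j$ is a uniform limit on $L$ of entire maps. Homogeneous manifolds
are Oka, and so are complements of algebraic sets of codimension $\geq2$ in affine
spaces (Grauert, Gromov \cite{gr}; see \cite{fo}, \S5.6).

\begin{thm}\label{okap} {\rm (Forstneri\v c \cite{fo}, Theorem 5.4.4)}
Let $F$ be a continuous map from a Stein manifold $X$ to an Oka manifold. Suppose
that $F$ is holomorphic on a closed analytic set $X_0$ and near a compact
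$\cO(X)$-convex set $K$. Then $F$ is deformed to a holomorphic map by a homotopy
which is fixed on $X_0$ and arbitrarily small on $K$.
\end{thm}

Applied to $X\times\C\supset X\times\{0,1\}$, this shows that homotopic
holomorphic maps are homotopic through holomorphic maps. The next theorem is
proved by Vassiliev's method \cite{va}.

\begin{thm}\label{aum} {\rm (Aumonier \cite{au}, Theorem 2.13 with $r=0$)}
Let $\delta\geq1$, and let $\mathfrak T$ be a closed real semi-algebraic subset of
real dimension $\leq2m-2$ in the total space of
$\cO(\delta)^{\oplus m}\to\bP^N$. The inclusion of the holomorphic sections
avoiding $\mathfrak T$ into the continuous sections avoiding $\mathfrak T$ is an
isomorphism on integral homology in degrees $<\delta$.
\end{thm}

\begin{thm}\label{qw} {\rm (Quillen, Wilson; \cite{to}, Theorems 2.1 and 2.2)}
For a finite complex $T$, and hence for a compact Hausdorff space, the map
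$\MUb^j(T)\to H^j(T,\Z)$ is bijective for $j\leq2$ and injective for $j\leq4$.
\end{thm}

\begin{thm}\label{kv} {\rm (Koll\'ar--Voisin \cite{kv}, Theorem 1.6)}
The Chow group of a smooth projective variety $V$ is generated by push-forwards of
products of divisor classes under flat morphisms $W\to V$ with $W$ smooth and
projective.
\end{thm}

We also use that a surjective submersion with contractible fibers is a homotopy
equivalence. Indeed it is a microfibration, hence a Serre fibration by \cite{we},
Lemma 2.2.

\section{A classifying space.}
Fix $p\geq1$ and $n\geq0$, and put $k=2n+3$. A $k$-connected map induces a
bijection on the homotopy classes of maps from any complex manifold of dimension
$\leq n$. All constructions of this section depend only on $p$, $n$ and a large
integer $d$.
\smallskip

{\bf (a) The target.}
The affine variety $G=GL_{2k}/(GL_k\times GL_k)$ is homotopy equivalent to a
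Grassmannian, and its tautological bundle $\gamma$ defines a $k$-connected map
$G\to BU$. Choose an algebraic vector bundle $E$ on $G$ with
$E\oplus TG\oplus\gamma$ trivial, and let $A$ be its total space. Take $N\geq k$
large, put $q=N+p$, and fix a closed algebraic embedding
$$
A\subset\C^{m-1}\times\{0\}\subset\C^m,\qquad m=\dim A+q .
$$
The normal bundle $\nu'$ of $A$ in $\C^{m-1}$ is stably isomorphic to $\gamma$.
Hence $\nu'$ and the normal bundle $\nu$ of $A$ in $\C^m$ define $k$-connected maps
$A\to BU(q-1)$ and $A\to BU(q)$. Let $a=(a_1,\dots,a_r)$ be generators of the
ideal of $A$.

\begin{lem}\label{eqn}
Let $Y$ be a closed complex submanifold of codimension $q-1$ of a Stein manifold
$T$, with $\dim Y\leq n$. Then there is a holomorphic map $f:T\times\C\to\C^m$,
transverse to $A$, with $f^{-1}(A)=Y\times\{0\}$.
\end{lem}
\begin{pf}
The normal bundle $\nu_Y$ is induced from $\nu'$ by a continuous map
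$\phi:Y\to G\subset A$. By Grauert's Oka principle we may take both $\phi$ and the
isomorphism $\beta:\nu_Y\to\phi^*\nu'$ holomorphic. Extend $\phi$ to
$f':T\to\C^{m-1}$. Its derivative induces a map $\beta':\nu_Y\to\phi^*\nu'$.
By Cartan's Theorem B, $\beta-\beta'$ lifts to $\nu_Y\to\C^{m-1}$, and this lift is
the derivative of a map $T\to\C^{m-1}$ vanishing on $Y$. Adding that map to $f'$,
we get $\beta'=\beta$.

Now $f'$ is transverse to $A$ along $Y$, so $f'^{-1}(A)=Y\sqcup Y'$ with $Y'$ closed
analytic. Choose $u\in\cO(T)$ with $u=1$ on $Y$ and $u=0$ on $Y'$, and put
$f(\tau,z)=(f'(\tau),(1+z)u(\tau)-1)$.
\end{pf}

{\bf (b) Equations with extra-zeros.}
Since $\dim A<m-N$, there are vectors $v_1,\dots,v_N$ spanning an $N$-plane which
meets the asymptotic cone of $A$ only at $0$. Let $P$ be the affine space of
polynomial maps $\C^N\to\C^m$ of the form
$$
f(t)=\sum_{i=1}^N t_i^d\,v_i+(\mbox{terms of degree}<d),
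$$
and let $I=\{(f,t): f(t)\in A\}$. Evaluation is a submersion, so $I$ is smooth of
dimension $\dim P-p$, and its ideal is generated by $g=a(f(t))$.

The map $I\to P$ is proper, hence finite. Otherwise there would be a sequence
$(f,t)\in I$ with $f$ bounded and $t\to\infty$. Then $f(t)/|t|^d$ would accumulate
at a non-zero vector lying both in the $N$-plane and in the asymptotic cone.

Choose monic polynomials $\chi_i$ over the coordinate ring $\C[P]$ with
$\chi_i(t_i)=0$ on $I$. The algebra
$\cC=\C[P][t]/(\chi_1(t_1),\dots,\chi_N(t_N))$ is finite and free over $\C[P]$, and
$\cC/(g)=\C[I]$. Writing $\cC_f$ for its fiber at $f$, we define
\begin{equation}\label{quad}
M=\{(f,e,y): f\in P,\ e\in\cC_f,\ y\in\cC_f^r,\quad e^2-e=g\cdot y\}.
\end{equation}
On $M\times_PI$ the function $e$ takes only the values $0$ and $1$. Let $\cY$ be the
part where $e=1$. The part where $e=0$ consists of the extra-zeros.

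\begin{lem}\label{model}
\begin{enumerate}
\item[{\rm (i)}] $M$ is a smooth connected affine variety, $M\to P$ is a submersion,
and $\cY$ is a finite manifold of codimension $p$ over $M$.
\item[{\rm (ii)}] The components of the fiber $M_f$ are contractible. They correspond
to the subsets of $f^{-1}(A)$ by $\xi\mapsto\cY_\xi$.
\item[{\rm (iii)}] Let $X$ be Stein, $f:X\to P$ holomorphic, and $Y$ open and closed in
$\{(x,t):f_x(t)\in A\}$. Then $f$ has a holomorphic lift $F:X\to M$ with $F^*\cY=Y$.
It is transverse to $\cY\to M$ if $(x,t)\mapsto f_x(t)$ is transverse to $A$ along $Y$.
\end{enumerate}
\end{lem}
\begin{pf}
The derivative of \eqref{quad} in $(e,y)$ is
$(\alpha,\beta)\mapsto(2e-1)\alpha-g\cdot\beta$. It is surjective because
$(2e-1)^2=1+4g\cdot y$. So $M\to P$ is smooth, and then $M\times_PI$ is smooth.

The idempotents of $\cC_f/(g)$ correspond to the subsets of $f^{-1}(A)$. For a fixed
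idempotent, $e$ ranges over an affine space, and $y$ over a translate of a fixed vector
space. This gives (ii). The general fiber is connected, since $f^{-1}(A)$ is empty for
general $f$. Hence $M$ is connected.

In (iii), $Y$ defines an idempotent section of the coherent sheaf $f^*\cC/(g)$.
Theorem B provides first $e$ and then $y$. The last assertion holds because $\cY$ is
locally the inverse image of $A$ under the submersion $M\times\C^N\to\C^m$.
\end{pf}

{\bf (c) Lengths.}
Let $\ell(f)$ be the length of the finite scheme $f^{-1}(A)$. Let $P'\subset P$ be the
Zariski open set where $(r+1)\ell(f)\leq d$, and $M'\subset M$ its inverse image. The next
lemma is a form of Tougeron's theorem that finite multiplicity holds in general \cite{tg}.

\begin{lem}\label{gen}
For each $c\geq1$ there is an integer $l$, independent of $d$, with the following property.
Let $(f_\tau)_{\tau\in T}$ be a holomorphic family in $P$ and let $O\subset\C^N$ be open.
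Suppose that for any $l$ or fewer points of $O$, the map taking $\tau$ to the $l$-jets of
$f_\tau$ at these points is a submersion. Then the $\tau$ for which $f_\tau^{-1}(A)\cap O$
has length $>cl$ are covered by countably many holomorphic images of manifolds of dimension
$\leq\dim T-c$.
\end{lem}
\begin{pf}
For a germ $\phi:(\C^N,0)\to\C^q$, Nakayama's lemma shows that $\dim\cO/(\phi)>j$ if and only
if $\dim\cO/(\phi,\mathfrak m^{j+1})>j$. So this condition defines an algebraic set $W_j$ of
$j$-jets.

Put $j'=(j+1)^N$. If $\phi$ is a polynomial of degree $\leq j$, then
$\phi+(t_1^{j+1},\dots,t_N^{j+1},0,\dots,0)$ has multiplicity $\leq j'$ by B\'ezout's theorem.
Thus $W_{j'}$ lies over $W_j$ and contains no whole fiber of the projection from $j'$-jets to
$j$-jets. Hence $\mathrm{codim}\,W_{j'}>\mathrm{codim}\,W_j$. We may therefore choose $l\geq c$
with $\mathrm{codim}\,W_l\geq c+N$.

If the length exceeds $cl$, then there are $c$ distinct solutions in $O$, or there is one of
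multiplicity $>l$. The first case is parametrized by a submanifold of $T\times O^c$ of
dimension $\dim T+cN-cq\leq\dim T-c$. In the second case we compose $f_\tau$ with $q$ local
equations of $A$. The pairs $(\tau,t)$ with jet in $W_l$ then form an analytic set of
dimension $\leq\dim T+N-(c+N)$.
\end{pf}

Polynomials of degree $<l(l+1)$ interpolate $l$-jets at $l$ points. Taking $T=P$, we get
\begin{equation}\label{codim}
\mathrm{codim}\,(P\setminus P')\to\infty\qquad(d\to\infty).
\end{equation}
From now on $d$ is so large that this codimension exceeds $k$.
\smallskip

{\bf (d) Sprays.}
Let $C$ be a commutative ring and $g\in C^r$. If $(e,y)$ solves $e^2-e=g\cdot y$, then so does
\begin{equation}\label{move}
\bigl(e+g\cdot z,\ \ y+(2e-1+g\cdot z)z+\kappa g\bigr)
\end{equation}
for every $z\in C^r$ and every alternating matrix $\kappa$.

\begin{lem}\label{alg}
Every solution $(e',y')$ with $e'\equiv e$ mod $(g)$ has the form \eqref{move}. Every solution
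of $(2e-1)\alpha=g\cdot\beta$ has the form $\alpha=g\cdot z$, $\beta=(2e-1)z+\kappa g$.
\end{lem}
\begin{pf}
Suppose that $\theta\alpha=g\cdot\beta$ and $1=\theta^2+g\cdot c$. Put $z=\theta\beta+\alpha c$.
Then $g\cdot z=\alpha$, and
$$
\beta-\theta z=(g\cdot c)\beta-(g\cdot\beta)c=\kappa g,\qquad
\kappa_{ij}=\beta_ic_j-c_i\beta_j .
$$
For the first assertion take $\theta=e+e'-1$, $\alpha=e'-e$, $\beta=y'-y$. For the second take
$\theta=2e-1$.
\end{pf}

\begin{lem}\label{spray}
There are morphisms $s_i:M\times\C^b\to M$ $(i=0,1,2)$ with $s_i(\xi,0)=\xi$ and the following
properties.
\begin{enumerate}
\item[{\rm (i)}] For $\xi\in M'$ the images of the derivatives $\partial_\lambda s_i(\xi,0)$ span
$T_\xi M$.
\item[{\rm (ii)}] Let $\Sigma\subset P$ be algebraic of codimension $\geq2$, and let $\xi$ lie over
a point $f\notin\Sigma$ with $f^{-1}(A)=\emptyset$. Then the set of $\lambda$ for which
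$s_i(\xi,\lambda)$ lies over $\Sigma$ has codimension $\geq2$.
\end{enumerate}
\end{lem}
\begin{pf}
Define $s_2$ by \eqref{move}, leaving $f$ fixed. By Lemma \ref{alg} its derivative spans the tangent
space of the fiber of $M\to P$. The set in (ii) is empty for $s_2$.

Let $\Lambda=\C[M]$. In $\Lambda[t]$ consider the ideal $\fa=(a(f(t)))$ of $M\times_PI$, the ideal
$\fa_1$ of $\cY$, and the ideal $\fa_0$ of the extra-zeros. We have $\fa_0+\fa_1=(1)$ and
$\fa_0\fa_1=\fa$, so that $\fa+\fa_i^2=\fa_i$. For $i=0,1$ let $H_i$ be the $\Lambda$-module of
$m$-tuples of elements of $\fa_i^2$ of degree $<d$ in $t$. Choose generators $h_1,\dots,h_b$ of $H_i$,
and put
$$
f^\lambda=f+\sum_j\lambda_jh_j:\ M\times\C^b\to P,\qquad
\fa^\lambda=(a(f^\lambda(t)))\subset\Lambda[\lambda,t].
$$
Since $a(f^\lambda)\equiv a(f)$ mod $\fa_i^2$, we have $\fa^\lambda+\fa_i^2=\fa_i$ in
$\Lambda[\lambda,t]$. So the image of $\fa_i$ in $\Lambda[\lambda,t]/\fa^\lambda$ is a finitely
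generated ideal equal to its square, and is generated by an idempotent. Consequently the idempotent
$e$ mod $\fa$, given at $\lambda=0$, extends to an idempotent of $\Lambda[\lambda,t]/\fa^\lambda$.

As $M\times\C^b$ is affine, this idempotent lifts to a solution $(e',y')$ of \eqref{quad} in
$(f^\lambda)^*\cC$. By Lemma \ref{alg}, a move \eqref{move} takes $(e',y')|_{\lambda=0}$ to $(e,y)$.
Extend its parameters $z,\kappa$ to $M\times\C^b$ and apply it to $(e',y')$. We obtain a lift $s_i$ of
$f^\lambda$ with $s_i(\xi,0)=\xi$. Adding dummy variables, we make $b$ the same for all three maps.

Let $\xi\in M'$ lie over $f$, and let $\fa_f\subset\C[t]$ be the ideal $(a(f(t)))$. It has $r$
generators, so
$$
\dim\C[t]/\fa_f^2\leq(r+1)\ell(f)\leq d .
$$
Hence this algebra is spanned by polynomials of degree $<d$. By Nakayama's lemma the map of finite
$\Lambda$-modules
$$
\Lambda[t]_{<d}\to\Lambda[t]/\fa^2=\Lambda[t]/\fa_0^2\times\Lambda[t]/\fa_1^2
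$$
is surjective near $\xi$. Thus $H_0+H_1=\Lambda[t]_{<d}^m$ near $\xi$, and the derivatives of $s_0$ and
$s_1$ together project onto $T_fP$. This proves (i).

If $f^{-1}(A)=\emptyset$, then $\Lambda[t]/\fa^2$ vanishes near $\xi$, and $H_i=\Lambda[t]_{<d}^m$
there. So $\lambda\mapsto f^\lambda(\xi)$ is an affine linear surjection onto $P$. This proves (ii).
\end{pf}

Let $s(\xi,\lambda)=s_2(s_1(s_0(\xi,\lambda^0),\lambda^1),\lambda^2)$ be the composed spray. Its derivative
in $\lambda$ at $0$ is surjective for $\xi\in M'$. We recall Gromov's lifting argument \cite{gr}.
Let $F_\tau:X\to M'$, $0\leq\tau\leq1$, be a homotopy of holomorphic maps from a Stein manifold, and let
$X_1\Subset X$. Then there are $0=\tau_0<\dots<\tau_j=1$ and holomorphic maps $\lambda_i:X_1\to\C^{3b}$ with
\begin{equation}\label{chain}
F_{\tau_i}=s(F_{\tau_{i-1}},\lambda_i)\quad\mbox{on }X_1 .
\end{equation}
Indeed, for a given $\tau$ choose a holomorphic complement to the kernel of $\partial_\lambda s(F_\tau,0)$.
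The inverse function theorem on this complement solves $F_{\tau''}=s(F_{\tau'},\lambda)$ over $X_1$ for all
$\tau',\tau''$ near $\tau$. The compactness of $[0,1]$ then gives \eqref{chain}.

\begin{prop}\label{oka}
Let $M^*\subset M'$ be a Zariski open set such that $\Gamma=M\setminus M^*$ lies over an algebraic set
$\Sigma\subset P$ of codimension $\geq2$. Then $M^*$ is an Oka manifold. In particular $M'$ is Oka.
\end{prop}
\begin{pf}
The points $\xi$ as in Lemma \ref{spray} (ii) form a non-empty Zariski open subset of $M^*$. Fix one of them,
$\xi_0$. Call a morphism $\Phi:\C^j\to M$ {\it admissible} if $\Phi(0)=\xi_0$ and $\Phi^{-1}(\Gamma)$ has
codimension $\geq2$ (or is empty). The constant map is admissible.

If $\Phi$ is admissible, so is $\Phi'(w,\lambda)=s_i(\Phi(w),\lambda)$. For suppose that $\Phi'^{-1}(\Gamma)$
contains an irreducible hypersurface $D$. By Lemma \ref{spray} (ii), $D$ does not dominate $\C^j$. Hence
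$D=D_0\times\C^b$ for a hypersurface $D_0$. Setting $\lambda=0$ gives $D_0\subset\Phi^{-1}(\Gamma)$, a
contradiction.

Let $F$ be a holomorphic map to $M^*$ from a convex neighborhood of a compact convex set $L$. Since $M^*$ is
connected, the constant map $\xi_0$ is homotopic to $F$ through holomorphic maps into $M^*$. By \eqref{chain} we
have $F=\Phi\circ\lambda$ near $L$, with $\Phi:\C^j\to M$ admissible and $\lambda$ holomorphic. The map $\lambda$
takes values in the Oka manifold $\C^j\setminus\Phi^{-1}(\Gamma)$. Approximate it by entire maps into that
manifold, and compose with $\Phi$.
\end{pf}

\begin{lem}\label{trans}
Apply Theorem \ref{okap} with the target $M^*$. If $X_0$ is empty, or is a submanifold such that $F|_{X_0}$ is
transverse to $\cY\to M$, then the resulting holomorphic map can be taken transverse to $\cY\to M$.
\end{lem}
\begin{pf}
We may assume $F$ holomorphic. Let $\phi_1,\dots,\phi_j\in\cO(X)$ have the common zero set $X_0$, and let $L$ be
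compact and $\cO(X)$-convex. For small $w_i\in\C^{3b}$ the map $s(F,\sum\phi_iw_i)$ sends a neighborhood of $L$ into
$M^*$. It equals $F$ on $X_0$, and off $X_0$ it is submersive in $w$. By Sard's theorem it is transverse near $L$ for
almost every small $w$.

Extend it to $X$ by a cut-off function and apply Theorem \ref{okap} again. Transversality on $L$ survives close
approximation near $L$, because $\cY\to M$ is proper. Repeat this along an exhaustion of $X$ with rapidly decreasing
errors, so that both the maps and the homotopies converge.
\end{pf}

{\bf (e) Topology.}
Let $B\subset\C^N$ be the closed ball of radius $1/2$ about $0$, and put $S=\partial B$ and $U=\C^m\setminus A$.
A continuous map $X\times S\to U$ extends to $X\times B\to\C^m$. Pulling back the Thom class of $A$ gives an element of
$$
MU^{2q}(X\times B,X\times S)=MU^{2p}(X).
$$
This defines a map $\Theta$ from $\Map(S,U)$ to the space $\underline{MU}_{2p}$ representing $MU^{2p}$. Suppose that the
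extension $f$ is holomorphic and transverse to $A$. By the Pontryagin--Thom definition of the class of a proper map,
\begin{equation}\label{theta}
\Theta(f)=\bigl[\{(x,t)\in X\times B: f(x,t)\in A\}\bigr].
\end{equation}

Let $Q_\delta$ be the space of polynomial maps $f:\C^N\to\C^m$ of degree $\leq\delta$ with $f(S)\subset U$. We also put
\begin{align*}
P_B&=\{f\in P: f(S)\subset U\},\\
M_B&=\{\xi=(f,e,y)\in M': f\in P_B,\ \cY_\xi=f^{-1}(A)\cap B\}.
\end{align*}
These sets are open, since $I\to P$ is proper.

\begin{lem}\label{stable}
The maps $\Theta$ and $M_B\to P_B$ are $k$-connected. So is $Q_\delta\to\Map(S,U)$ for large $\delta$.
\end{lem}
\begin{pf}
The space $U$ is $(2q-2)$-connected. The fibration $\Map(S,U)\to U$ shows that $\Map(S,U)$ is simply connected, and that
for $j\leq k$
$$
\pi_j\Map(S,U)=\pi_{j+2N-1}(U)=\pi_{j+2N}(\C^m,U).
$$
On this group $\Theta$ is the composite
$$
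\pi_{j+2N}(\C^m,U)\to\pi_{j+2N}\mathrm{Th}(\nu)\to\pi_{j+2N}MU(q)\to\pi_j\underline{MU}_{2p},
$$
where $\mathrm{Th}$ denotes the Thom space. Since $j+2N\leq4q-3$, the first map is bijective by the Blakers--Massey theorem,
and the third is bijective because we are in the stable range. The second is bijective because $\mathrm{Th}(\nu)\to MU(q)$ is
$(k+2q)$-connected.

The map $M_B\to P_B\cap P'$ is a surjective submersion with contractible fibers, by Lemma \ref{model}. The inclusion of
$P_B\cap P'$ in $P_B$ is $k$-connected by \eqref{codim}.

Finally, trivialize $\cO(\delta)$ over $\C^N$ and take $\mathfrak T=S\times A$ in Theorem \ref{aum}. This set is closed and has
real dimension $2m-2p-1$. The holomorphic sections avoiding it form $Q_\delta$, and the space of continuous ones is homotopy
equivalent to $\Map(S,U)$. The space $Q_\delta$ is simply connected, being the complement in a vector space of a closed
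semi-algebraic set of real codimension $\geq2p+1$. Whitehead's theorem completes the proof.
\end{pf}

Let $M^\circ\subset M'$ be the Zariski open set where $\cY_\xi$ has length $\leq1$. Over it $\cY$ is a closed submanifold
$\cY^\circ\subset M^\circ$.

\begin{lem}\label{unstable}
$M^\circ$ is Oka, and the Pontryagin--Thom map $M^\circ\to MU(p)$ of $\cY^\circ$ is $k$-connected.
\end{lem}
\begin{pf}
Having two distinct solutions of $f(t)\in A$ is a condition on $f$ of codimension $\geq2q-2N=2p$. Having a multiple solution is
a condition of codimension $\geq q+(p+1)-N=2p+1$. So Proposition \ref{oka} applies.

By \eqref{codim}, for the second assertion we may replace $M^\circ$ by the set of all $\xi\in M$ where $\cY_\xi$ has length $\leq1$.
Then $M^\circ\setminus\cY^\circ\to P$ is a surjective submersion with contractible fibers. Hence $M^\circ\setminus\cY^\circ$ is
contractible, and $M^\circ$ is homotopy equivalent to the Thom space of the normal bundle of $\cY^\circ$. It remains to see that this
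bundle defines a $k$-connected map $\cY^\circ\to BU(p)$.

Let $I^\circ\subset I$ be the set where $df_t:\C^N\to\nu_{f(t)}$ is injective. The map $\cY^\circ\to I^\circ$ is a surjective
submersion with contractible fibers, and the normal bundle of $\cY^\circ$ is the pull-back of $\mathrm{coker}\,df_t$. Moreover
$I^\circ$ is an affine bundle over $\C^N\times\mathrm{Inj}(\C^N,\nu)$, where $\mathrm{Inj}(\C^N,\nu)\to A$ is the bundle of linear
injections. The latter is the homotopy pull-back of $A\to BU(q)\leftarrow BU(p)$. Its map to $BU(p)$ classifies the cokernel, and is
$k$-connected because $A\to BU(q)$ is.
\end{pf}

\section{Proofs.}
\hskip12pt{\bf (a) Proof of Theorem \ref{sub}.}
Let $n=\dim X$. We first show that, for $d$ large in terms of $n$ and $p$, every closed complex submanifold $Y\subset X$ of
codimension $p$ equals $F^{-1}(\cY^\circ)$ for some transverse holomorphic map $F:X\to M^\circ$.

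Apply Lemma \ref{eqn} to $Y\times\{0\}\subset X\times\C^{N-1}$, and replace the resulting map $f$ by
$$
f'(x,t)=f(x,0)+\partial_tf(x,0)\,t+h(t)+\sum t_i^dv_i .
$$
Here $h$ is a polynomial map of degree $<d$ without constant or linear terms. The $1$-jet along $X\times\{0\}$ is unchanged. So
$Y\times\{0\}$ is open and closed in $f'^{-1}(A)$, and $f'$ is transverse to $A$ along it. The point $t=0$ contributes at most $1$ to
$\ell(f'_x)$. Apply Lemma \ref{gen} with $c=n+1$, $O=\C^N\setminus\{0\}$ and $\tau=(x,h)$. For almost every $h$ we get
$\ell(f'_x)\leq1+cl$ for all $x\in X$. So $f'$ maps $X$ into $P'$ when $d$ is large, and Lemma \ref{model} (iii) gives $F$.

Holomorphically cobordant submanifolds have homotopic Pontryagin--Thom maps, so the map in (i) is well defined. By Lemma
\ref{unstable}, any map $X\to MU(p)$ lifts up to homotopy to $M^\circ$. Theorem \ref{okap} and Lemma \ref{trans} make the lift
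holomorphic and transverse. This proves surjectivity.

If $Y_0$ and $Y_1$ have homotopic Pontryagin--Thom maps, then their maps $F_0,F_1:X\to M^\circ$ are homotopic. They extend
continuously from $X\times\{0,1\}$ to $X\times\C$, and hence to a transverse holomorphic map $X\times\C\to M^\circ$. The inverse image
of $\cY^\circ$ is a holomorphic cobordism. This proves (i).

In (ii), write $Y=F^{-1}(\cY^\circ)$ on a Stein neighborhood of $K$. By Lemma \ref{unstable} and homotopy extension, the germ of $F$
along $K$ extends continuously to $X$. Approximate it on a compact $\cO(X)$-convex neighborhood of $K$ by transverse holomorphic maps
$X\to M^\circ$. Their inverse images of $\cY^\circ$ converge to $Y$ near $K$.
\smallskip

{\bf (b) Existence of finite manifolds.}
\begin{prop}\label{exist}
Let $X$ be a Stein manifold, $p\geq1$ and $\alpha\in MU^{2p}(X)$. Then $\alpha=F^*[\cY]$ for a holomorphic map $F:X\to M$ transverse to
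$\cY\to M$. In particular $\alpha$ is the class of a finite manifold over $X$.
\end{prop}
\begin{pf}
By Lemma \ref{stable}, $\alpha$ comes from a map $X\to Q_\delta$. The semi-algebraic set $Q_\delta$ has a compact deformation retract $L$,
and we may assume that $X$ maps into $L$. The polynomial $\sum t_i^dv_i$ tends to $0$ on $B$ as $d\to\infty$. So for large $d$, adding it
maps $L$ into $P_B$ without changing the homotopy class of $L\to\Map(S,U)$.

Lift the resulting map $X\to P_B$, up to homotopy, to $F:X\to M_B$. Formula \eqref{theta}, applied over $M_B$, gives $F^*[\cY]=\alpha$.
Now deform $F$ in the Oka manifold $M'$ to a transverse holomorphic map.
\end{pf}

{\bf (c) The cycle map and pull-backs.}
A Stein compactum has a basis of neighborhoods which are semi-analytic Stein compacta, and both sides of Theorem \ref{main} pass to the
limit. So in (c)--(e) we assume that $K$ is semi-analytic. We write $X$ for a Stein neighborhood of $K$, which we shrink as needed.

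Totaro's argument shows that $\cl$ is well defined on $\CH^p(K)$, and that
\begin{equation}\label{cl}
\cl\cyc{W}=[W]\quad\mbox{in }\MUb^{*}(K)
\end{equation}
for every proper holomorphic map $W\to X$ from a manifold. We recall the argument, taking all groups along the inverse images of $K$.
Let $W$ be connected with image $Z$, and let $\tilde Z$ be a resolution of $Z$. Choose a smooth modification $W'\to W$ which maps to
$\tilde Z$. By Theorem \ref{qw}, the class of $W'\to W$ is $1$ in $\MUb^0$. Likewise the class of $W'\to\tilde Z$ is the degree if
$\dim W=\dim Z$, and is $0$ otherwise. Pushing forward to $X$ gives \eqref{cl} and the independence of the resolution. A principal divisor
on $W$ has class $0$ in $\MUb^2=H^2$. By \eqref{cl}, $\cl$ vanishes on its push-forward.

The ring $R=\cO(K)$ of germs of holomorphic functions is Noetherian \cite{fr}. It is regular, since its local rings at maximal ideals have
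the same completions as the rings $\cO_{X,x}$, $x\in K$. By Theorems A and B, its prime ideals correspond to the irreducible germs of
analytic sets along $K$, and their residue fields are the fields of germs of meromorphic functions. Thus $\CH^p(K)$ is the Chow group of the
scheme $\Spec R$.

A holomorphic germ $\phi:K\to V$ into a smooth affine variety is the same as a morphism $\Spec R\to V$. It induces
$\phi^*:\CH^p(V)\to\CH^p(K)$: take the flat base change to $V\times\Spec R$ and then the Gysin map of the graph. We use the following standard
properties (\cite{fu}, Chapters 6 and 7, and \S20.1).
\begin{enumerate}
\item[(F1)] $\phi^*$ is compatible with morphisms of smooth varieties, and with restriction to a regular closed subscheme of $\Spec R$.
\item[(F2)] If $Y$ is an algebraic finite manifold over $V$ and $\phi$ is transverse to it, then $\phi^*\cyc{Y}=\cyc{\phi^*Y}$.
\item[(F3)] The restrictions of a morphism $\Spec R[\tau]\to V$ to $\tau=0$ and $\tau=1$ induce the same map.
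\end{enumerate}

\begin{lem}\label{pop}
Every element of $\CH^p(K)$ has the form $\phi^*z$, for some $\phi:K\to V$ and $z\in\CH^p(V)$.
\end{lem}
\begin{pf}
Taking products of varieties, we reduce to the cycle $Z$ of a prime ideal $\mathfrak p=(u_1,\dots,u_j)$. We may assume that $u_1,\dots,u_p$ are
regular parameters of $R_{\mathfrak p}$. Then there are relations $\sigma u_l=\sum_{i\leq p}c_{li}u_i$ with $\sigma\notin\mathfrak p$.

By Popescu's theorem \cite{po}, the regular $\C$-algebra $R$ is a filtered colimit of smooth $\C$-algebras. So these elements and relations come from
some $\phi:\Spec R\to V$. Near the point $\phi(\mathfrak p)$, the subscheme $\{u_1=\dots=u_j=0\}$ of $V$ is defined by $u_1,\dots,u_p$. These functions
are independent modulo the square of the maximal ideal, since their images in $R_{\mathfrak p}$ are. So the subscheme is smooth of codimension $p$
there. Its component $Z'$ through $\phi(\mathfrak p)$ satisfies $\phi^{-1}(Z')=Z$ as schemes. Hence $\phi^*Z'=Z$.
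\end{pf}

{\bf (d) Cobordism implies rational equivalence.}
\begin{prop}\label{uniq}
Let $Y_0,Y_1$ be finite manifolds of codimension $p\geq1$ over a neighborhood of $K$. If $[Y_0]=[Y_1]$ in $MU^{2p}(K)$, then $\cyc{Y_0}=\cyc{Y_1}$ in
$\CH^p(K)$.
\end{prop}
\begin{pf}
Let $n=\dim X$. We may assume that $[Y_0]=[Y_1]$ in $MU^{2p}(X)$. In the first two steps $Y$ is either of the two manifolds.

{\it Step 1: polynomial equations.}
Since $Y$ is Stein, it embeds over $X$ as a closed submanifold of $X\times\C^{N-1}\times\{0\}\subset X\times\C^N$. After shrinking $X$, finiteness gives
polynomials $\mu_i(x,t_i)$ vanishing on $Y$, monic in $t_i$ of degree $d_i$, with bounded holomorphic coefficients. Rescaling $t$, we may assume that their
common zeros lie in $X\times\frac12B$.

Let $f:X\times\C^N\to\C^m$ be given by Lemma \ref{eqn}. Weierstrass division gives $f=\rho+\sum\mu_i\psi_i$, with $\rho$ polynomial in $t$. Replace each
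$\psi_i$ by a Taylor polynomial in $t$ of high degree, and shrink $X$. This does not change $f$ on $Y$, and changes it arbitrarily little near $X\times B$.
By transversality the new inverse image of $A$ in $X\times B$ is a small normal graph over $Y$. It contains $Y$, so it equals $Y$.

We have obtained holomorphic maps $f_0,f_1:X\to Q_\delta$, with $\delta$ large, which cut out $Y_0,Y_1$ transversally in $X\times B$. By \eqref{theta} and
Lemma \ref{stable} they are joined by a homotopy $f_\tau:X\to Q_\delta$. After shrinking $X$, its image is relatively compact in $Q_\delta$.

{\it Step 2: general extra-zeros.}
For large $d>\delta$ we add to $f$ the polynomial
$$
\eta=\sum_i\mu_i(x,t_i)\bigl(t_i^{d-d_i}v_i+h_i(t)\bigr),\qquad\deg h_i<d-d_i .
$$
It vanishes on $Y$. It is arbitrarily small near $X\times B$ if $d$ is large and then $h=(h_i)$ is small. So $f+\eta$ maps $X$ into $P_B$, and still cuts out
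$Y$ transversally in $X\times B$. For each $x$ the solutions in $B$ have length at most $d_1\cdots d_N$.

Given $x$ and finitely many points outside $B$, some linear combination of the $\mu_i$ is non-zero at all of them. Hence for large $d$, Lemma \ref{gen}
applies with $c=n+1$, $O=\C^N\setminus B$ and $\tau=(x,h)$. For almost every small $h$ we get
$$
\ell(f_x+\eta_x)\leq d_1\cdots d_N+cl\qquad(x\in X).
$$
This bound does not depend on $d$. So $f+\eta$ maps $X$ into $P_B\cap P'$ when $d$ is large.

{\it Step 3: conclusion.}
We use the same $d$ for $Y_0$ and $Y_1$. Lemma \ref{model} (iii) lifts $f_j+\eta_j$ to a transverse holomorphic map $F_j:X\to M_B$ with $F_j^*\cY=Y_j$. As
the $\eta_j$ are small, $f_\tau+(1-\tau)\eta_0+\tau\eta_1$ is a homotopy in $P_B$. By Lemma \ref{stable}, $F_0$ and $F_1$ are homotopic in $M_B$. Since $M'$ is
Oka, they are homotopic through holomorphic maps into $M'$.

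By \eqref{chain}, we pass from $F_0$ to $F_1$ near $K$ in finitely many steps $F\mapsto s(F,\lambda)$. The spray $s$ is algebraic, so $s(F,\tau\lambda)$ is a
morphism $\Spec R[\tau]\to M$. By (F3) and (F2),
$$
\cyc{Y_0}=F_0^*\cyc{\cY}=F_1^*\cyc{\cY}=\cyc{Y_1}.
$$
\end{pf}

Propositions \ref{exist} and \ref{uniq} define, for $p\geq1$, a map
$$
\Psi:MU^{2p}(K)\to\CH^p(K),\qquad\Psi[Y]=\cyc{Y}\quad(Y\mbox{ finite}).
$$
It is additive, since we may take disjoint unions. By \eqref{cl}, $\cl\circ\Psi$ is the projection onto $\MUb^{2p}(K)$.
\smallskip

{\bf (e) Proof of Theorem \ref{main}.}
It remains to pass from finite maps to proper ones. Apart from the finiteness, the next lemma is due to Huang \cite{hu}. We include a short derivation from
Theorem \ref{kv}.

\begin{lem}\label{fin}
Let $V$ be a smooth affine variety, and let $Y\to V$ be a projective morphism with $Y$ smooth and $\dim V-\dim Y=p\geq1$. Then there are algebraic finite
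manifolds $Y_\pm$ over $V$ such that $[Y]=[Y_+]-[Y_-]$ in $MU^{2p}(V)$ and $\cyc{Y}=\cyc{Y_+}-\cyc{Y_-}$ in $\CH^p(V)$.
\end{lem}
\begin{pf}
We use the algebraic cobordism $\Omega^*$ of Levine--Morel \cite{lm}. It is generated by projective morphisms from smooth varieties, and it maps to $MU^{2*}$ and
to $\CH^*$. Its coefficient ring is $\bL=MU^{2*}(\mathrm{pt})$, and $\Omega^*\otimes_\bL\Z=\CH^*$. It is enough to prove the identity in $\Omega^p(V)$. By
compactification and resolution we may take $V$ projective instead of affine.

Consider the subgroup of $\Omega^*(V)$ generated by the classes
$$
\pi_*\bigl(c_1(L_1)\cdots c_1(L_j)\bigr),
$$
where $\pi:W\to V$ is flat, $W$ is smooth projective, and the $L_i$ are line bundles. It is an $\bL$-submodule, since $W$ may be multiplied by any smooth projective
variety. It maps onto $\CH^*(V)$ by Theorem \ref{kv}. As $\Omega^i(V)=0$ for $i>\dim V$, descending induction on the degree shows that it is all of $\Omega^*(V)$.
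So it suffices to treat one such class of degree $p$.

Let $H$ be very ample on $W$, let $w=\dim W$, and put $\beta(\sigma)=\prod_ic_1(L_i\otimes H^\sigma)$. Let $T$ be the endomorphism of $\bL[[u_1,\dots,u_j,h]]$ which
replaces each $u_i$ by its formal group sum with $h$. Then $T-1$ is linear over $\bL[[h]]$ and has image in $(h)$. Since $c_1(H)^{w+1}=0$, the $(w+1)$-st difference of
the function $\beta$ vanishes. Hence $\beta(0)$ is an integral combination of values $\beta(\sigma)$ with $\sigma$ as large as we like.

We may therefore assume that each $L_i$ is very ample, and that any $\dim V+1$ points impose independent conditions on its sections. The sections vanishing on a given
variety of positive dimension then form a subspace of codimension $>\dim V$. So a general section vanishes on no positive-dimensional component of any fiber over $V$.
Cutting successively by general sections, we lower the fiber dimension each time until it is $0$. The fibers of $\pi$ have dimension $j-p$. So the resulting smooth
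complete intersection is finite over $V$.
\end{pf}

For $Y\to V$ as in Lemma \ref{fin} and any $\phi:K\to V$, we claim that
\begin{equation}\label{key}
\Psi(\phi^*[Y])=\phi^*\cyc{Y}.
\end{equation}
By the lemma we may assume $Y$ finite over $V$. Embed $V$ in $\C^j$, and let $\varrho$ be a holomorphic retraction of a neighborhood onto $V$. The map
$\tilde\phi(x,w)=\varrho(\phi(x)+w)$ is a submersion near the semi-analytic Stein compactum $\tilde K=K\times\{0\}\subset X\times\C^j$.

Represent $\phi^*[Y]$ by a finite manifold $Y'$ over $X$. The finite manifolds $\tilde\phi^*Y$ and $Y'\times\C^j$ have the same class in
$MU^{2p}(\tilde K)=MU^{2p}(K)$. By (F2) and Proposition \ref{uniq},
$$
\tilde\phi^*\cyc{Y}=\cyc{Y'\times\C^j}\quad\mbox{in }\CH^p(\tilde K).
$$
Restricting to $w=0$ by (F1), we get $\phi^*\cyc{Y}=\cyc{Y'}$. This is \eqref{key}.

By Lemma \ref{pop}, resolution of singularities and \eqref{key}, the map $\Psi$ is surjective.

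The kernel of $MU^{2p}(K)\to\MUb^{2p}(K)$ is generated by the products $[E]\,\beta$, where $E$ is a smooth projective variety of dimension $i>0$ and
$\beta\in MU^{2p+2i}(K)$. By Proposition \ref{exist} in codimension $p+i$ we have $\beta=F^*[\cY]$, where $F:K\to M$ and $\cY\to M$ is algebraic. Apply \eqref{key} to
$E\times\cY\to M$. The cycle of this map is zero, so $\Psi([E]\,\beta)=0$.

Thus $\Psi$ induces a surjection $\MUb^{2p}(K)\to\CH^p(K)$ with left inverse $\cl$. Hence $\cl$ is bijective for $p\geq1$. For $p=0$ this is Theorem \ref{qw}.

Finally, \eqref{key} gives $\cl\circ\phi^*=\phi^*\circ\cl$. Any two classes on $K$ come from a common $V$, and their intersection product is
$\phi^*z\cdot\phi^*z'=\phi^*(z\cdot z')$. On $V$ the map $\cl$ is multiplicative (\cite{to}, Theorem 4.1). So this product is independent of the choices, and $\cl$ is a
ring isomorphism.
\smallskip

{\bf (f) Proof of Corollary \ref{global}.}
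Resolving the components of a locally finite cycle lifts its cohomology class to $MU^{2p}(X)$. The converse is Proposition \ref{exist}, the case $p=0$ being trivial.
This proves (i).

If $X$ has finite homotopy type, then its identity map is homotopic to a map into a Stein compactum $K\subset X$. So $\MUb^*(X)\to\MUb^*(K)$ is injective. Hence $\cl$ is
well defined on the cycles of $X$, and Theorem \ref{main} identifies its kernel. It is surjective by Proposition \ref{exist} (by Theorem \ref{qw} if $p=0$).
\smallskip

{\bf (g) Proof of Corollary \ref{banach}.}
Let $K$ be a semi-analytic Stein compactum and $R=\cO(K)$. By Lemma \ref{pop}, the map $\CH^p_{\rm lis}(R)\to\CH^p(K)$ is surjective. Both groups are isomorphic to the Zariski
cohomology group $H^p(\Spec R,\mathcal K_p)$ of the $K$-theory sheaf. For the first this is the Bloch--Quillen formula, Popescu's theorem and passage to the limit. For the second
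it is Gersten's conjecture for regular rings containing a field, proved by Panin \cite{pa}. As $K$ is a finite polyhedron, Theorem \ref{main} shows that these groups are finitely
generated. So the surjection is bijective. Passing to the limit, we get for every Stein compactum
\begin{equation}\label{lis}
\CH^*_{\rm lis}(\cO(K))\cong\MUb^{2*}(K).
\end{equation}

For a finite family $u=(u_1,\dots,u_j)$ in $\cA$, let $K_u\subset\C^j$ be the polynomial hull of its joint spectrum. Every polynomial relation among the $u_i$ holds on $K_u$. Hence
$\Sp\cA=\varprojlim K_u$, and $\MUb^*(\Sp\cA)=\varinjlim\MUb^*(K_u)$.

A morphism $\Spec\cA\to V\subset\C^j$ is such a family with $K_u\subset V$. It induces a continuous map $\Sp\cA\to V$, and so $\cl$ gives a ring homomorphism
$\CH^*_{\rm lis}(\cA)\to\MUb^{2*}(\Sp\cA)$. By the holomorphic functional calculus and Theorem B, the map $\C[V]\to\cA$ factors through the ring $\cO_V(K_u)$ of germs on $V$.

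Surjectivity now follows from \eqref{lis} with $V=\C^j$. For injectivity, note that every element of $\CH^p_{\rm lis}(\cA)$ comes from a single $z\in\CH^p(V)$. Suppose that $\cl(z)$
vanishes on $\Sp\cA$. After enlarging $u$, and multiplying $V$ by an affine space, $\cl(z)$ vanishes on $K_u$. By \eqref{lis}, $z$ becomes zero in $\CH^p_{\rm lis}(\cO_V(K_u))$, and
hence in $\CH^p_{\rm lis}(\cA)$.

\section{Examples.}
\hskip12pt{\bf (a) Stein's divisors.}
If a finite complex has torsion-free cohomology, then $\MUb^*=H^*$ for it (\cite{to}, \S1). Let $X=(\C^*)^n$, and let $K$ be a product of closed annuli containing the unit torus.
Then $\CH^*(K)$ is the even part of the exterior algebra on the standard generators $e_1,\dots,e_n$ of $H^1(X,\Z)$. Stein's divisor
$$
D_{jl}:\qquad z_l=z_j^{\,i}=e^{i\log z_j}
$$
has class $\pm e_je_l$, with a sign independent of $j$ and $l$ (\cite{ahn}, \S4). So these divisors generate the Chow ring.

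For $n=3$, the case considered in \cite{ahn}, \S5 (b), the product of any two divisors is zero. For $n=4$, the surfaces $D_{12}\cap D_{34}$ and $D_{13}\cap D_{24}$ are copies of $\C^2$
with opposite classes. Each of them generates $\CH^2(K)\cong\Z$, and their sum is rationally trivial on every relatively compact open subset of $X$.
\smallskip

{\bf (b) Low dimensions.}
If $K$ lies in a manifold of dimension $n\leq6$, then $\CH^*(K)=H^{2*}(K,\Z)$. Indeed, $K$ has a basis of neighborhoods homotopy equivalent to finite complexes of dimension $\leq6$.
The Atiyah--Hirzebruch differentials leaving $H^4$ and $H^6$ vanish for reasons of degree, and $MU^6=H^6$. Theorem \ref{qw} gives the rest.

The bound is sharp. By Eliashberg \cite{el}, some Stein manifold of dimension $7$ has the homotopy type of a finite $7$-skeleton of $K(\Z,4)$. Its fundamental class in $H^4$ has
$Sq^3\neq0$, and so does not come from $MU^4$.
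\smallskip

{\bf (c) Cohomology does not suffice.}
Every compact polyhedron in $\R^n$ is a Stein compactum in $\C^n$. So $\MUb^{2*}(T)$ is a Chow ring for every finite complex $T$. Totaro \cite{to} found complexes for which
$\MUb^6\to H^6$ is not injective. The corresponding cycles of codimension three are homologous to zero but not rationally trivial. By Theorem \ref{qw} there are no such cycles in
codimension two.
\smallskip

{\bf (d) Convex sets.}
The hypothesis of Theorem \ref{sub} (ii) always holds for a compact convex set $K\subset\C^n$. Thus every closed complex submanifold of a neighborhood of $K$ is a limit near $K$ of
closed complex submanifolds of $\C^n$, whatever its codimension and its normal bundle.

\section{Some questions.}
Lemmas \ref{pop} and \ref{fin} and the chain \eqref{chain} use compactness. On the whole of $X$ the singularities of a cycle may be of unbounded complexity, and we leave the following open.

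\begin{quest}
Let $X$ be a Stein manifold of finite homotopy type. If a cycle is rationally trivial on every relatively compact open set, is it rationally trivial on $X$?
\end{quest}

The manifolds $M'$ and $M^\circ$ and their sprays are algebraic. In view of \cite{cg} and of the question on growth in \cite{ahn}, \S5, it is natural to ask

\begin{quest}
Let $X$ be a smooth affine variety. Is every element of $\MUb^{2p}(X)$ the class of an analytic cycle of finite order?
\end{quest}

\begin{thebibliography}{99}
\bibitem{ahn} M. Abe, S. Hamano and J. Noguchi, On Oka's extra-zero problem, arXiv preprint, Version 1, August 2011.
\bibitem{ao} K. Aoki, The Oka principle for \'etale Chow groups, arXiv:2609.09871.
\bibitem{adf} A. Asok, B. Doran and J. Fasel, Smooth models of motivic spheres and the clutching construction, Int. Math. Res. Not. (2017).
\bibitem{ah} M. F. Atiyah and F. Hirzebruch, Analytic cycles on complex manifolds, Topology {\bf 1} (1962).
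\bibitem{au} A. Aumonier, An h-principle for complements of discriminants, Geom. Topol. {\bf 29} (2025); arXiv:2112.00326.
\bibitem{be1} O. Benoist, \'Etale cohomology of algebraic varieties over Stein compacta, Invent. Math. (2025); arXiv:2305.06054.
\bibitem{be2} O. Benoist, \'Etale cohomology of Stein algebras, arXiv:2604.05625.
\bibitem{bu} V. M. Buchstaber, Modules of differentials of the Atiyah--Hirzebruch spectral sequence II, Math. USSR-Sb. {\bf 12} (1970).
\bibitem{cg} M. Cornalba and P. Griffiths, Analytic cycles and vector bundles on non-compact algebraic varieties, Invent. Math. {\bf 28} (1975).
\bibitem{el} Y. Eliashberg, Topological characterization of Stein manifolds of dimension $>2$, Internat. J. Math. {\bf 1} (1990).
\bibitem{ehksy} E. Elmanto, M. Hoyois, A. A. Khan, V. Sosnilo and M. Yakerson, Modules over algebraic cobordism, Forum Math. Pi {\bf 8} (2020).
\bibitem{fo} F. Forstneri\v c, Stein Manifolds and Holomorphic Mappings, 2nd ed., Springer, 2017.
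\bibitem{fss} F. Forstneri\v c, J. Smrekar and A. Sukhov, On the Hodge conjecture for $q$-complete manifolds, Geom. Topol. {\bf 20} (2016).
\bibitem{fr} J. Frisch, Points de platitude d'un morphisme d'espaces analytiques complexes, Invent. Math. {\bf 4} (1967).
\bibitem{fu} W. Fulton, Intersection Theory, 2nd ed., Springer, 1998.
\bibitem{gr} M. Gromov, Oka's principle for holomorphic sections of elliptic bundles, J. Amer. Math. Soc. {\bf 2} (1989).
\bibitem{hu} C. Huang, Smoothing low-dimensional cycles in algebraic cobordism, arXiv:2605.04347.
\bibitem{ka} M. Kazarian, Multisingularities, cobordisms, and enumerative geometry, Russian Math. Surveys {\bf 58} (2003).
\bibitem{kv} J. Koll\'ar and C. Voisin, Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension, Ann. of Math. {\bf 200} (2024).
\bibitem{lm} M. Levine and F. Morel, Algebraic Cobordism, Springer, 2007.
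\bibitem{oka} K. Oka, Sur les fonctions analytiques de plusieurs variables III, J. Sci. Hiroshima Univ. Ser. A {\bf 9} (1939).
\bibitem{pa} I. Panin, The equicharacteristic case of the Gersten conjecture, Proc. Steklov Inst. Math. {\bf 241} (2003).
\bibitem{po} D. Popescu, General N\'eron desingularization and approximation, Nagoya Math. J. {\bf 104} (1986).
\bibitem{to} B. Totaro, Torsion algebraic cycles and complex cobordism, J. Amer. Math. Soc. {\bf 10} (1997).
\bibitem{tg} J.-C. Tougeron, Id\'eaux de fonctions diff\'erentiables, Springer, 1972.
\bibitem{va} V. A. Vassiliev, Complements of Discriminants of Smooth Maps: Topology and Applications, Amer. Math. Soc., 1994.
\bibitem{we} M. Weiss, What does the classifying space of a category classify?, Homology Homotopy Appl. {\bf 7} (2005).
\end{thebibliography}
\end{document}
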